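\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{sublemma}[thm]{Sublemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\epsilon}
\newcommand{\mass}{\mathsf m}
\renewcommand{\Re}{\operatorname{Re}}

\title{Strong mixing for aperiodic Lorentz gas flows\\ with infinite horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove strong mixing, for continuous observables with compact support, for
planar Lorentz gas flows with no periodicity. The scatterers are small discs
centred on a Delone set. The only other assumption is that long free flights
stay close to finitely many directions, so the horizon may be infinite. This
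covers the Penrose tiling and the other cut-and-project quasicrystals, as well
as arbitrary small displacements of their points. The normalization is
$t^{1+o(1)}$, and the flow is recurrent and ergodic. Translation symmetry is
replaced by time reversal, through two results: 1) a reversible, almost Markov
coding of the flow; 2) a local limit theorem which compares correlations with
the heat kernel of a reversible random walk on $\Z^2$.
\end{abstract}

\section{Introduction and Main result}

This paper concerns the mixing of the planar Lorentz gas in continuous time when
the scatterers are not arranged periodically. Let $\mathcal P\subset\R^2$ be a
Delone set: its points are at mutual distance at least $d_0$, and every point of
the plane is within $\rho d_0$ of $\mathcal P$. Remove from the plane the open
discs of radius $r<d_0/2$ centred on $\mathcal P$, and call $\Omega$ what is
left. A point particle moves in $\Omega$ at unit speed and is reflected
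elastically by the discs. This defines a flow $(\Phi_t)$ on
$\mathcal M=\Omega\times\mathbb S^1$, where incoming and outgoing vectors at a
collision are identified. The flow preserves the infinite Lebesgue measure $\nu$.

We allow the horizon to be infinite, under the following condition.
\begin{itemize}
\item[(F)] There are a finite nonempty set of directions and $\Gamma>0$ such
that every segment of length $\ell$ in $\Omega$ makes an angle at most
$\Gamma/\ell$ with one of these directions.
\end{itemize}
Condition (F) holds for all gases with bounded free flights, for all periodic
gases, and for quasicrystals (Appendix~\ref{app}).

As in \cite{K,PT}, \emph{strong mixing} means that there is a single
normalization $a_t\to\infty$ such that
\begin{equation}\label{eq:mix}
a_t\int_{\mathcal M}f\cdot g\circ\Phi_t\,d\nu\longrightarrow
\int_{\mathcal M}f\,d\nu\int_{\mathcal M}g\,d\nu\qquad(t\to\infty)
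\end{equation}
for a suitable class of observables $f,g$.

For \emph{periodic} gases this is understood. For the collision map it comes
from the local limit theorems of Sz\'asz and Varj\'u \cite{SV04,SV07}. For the
flow it was proved by Dolgopyat and N\'andori \cite{DN20} when the horizon is
finite, with $a_t$ of order $t$. P\`ene and Terhesiu \cite{PT} proved it when the
horizon is infinite, with $a_t$ of order $t\log t$ in the plane. All these proofs
pass to a compact quotient and use Fourier analysis on the group of translations.

Much less is known for \emph{aperiodic} gases. Lenci \cite{L03,L06} showed, for
finite horizon, that recurrence implies ergodicity and is topologically typical.
Lenci and Troubetzkoy \cite{LT} constructed recurrent examples with unbounded
flights. Canestrari and Lenci \cite{CL} recently proved the K-property, assuming
recurrence. There are limit theorems for local perturbations of periodic gases
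with finite horizon \cite{DSV}, results on global observables for asymptotically
periodic gases \cite{DN22}, and results for gases with lazy gates \cite{DL}.
Transport in quasicrystals was raised as a problem by Sz\'asz \cite{Sz}. For
small scatterers these gases have corridors \cite{KSS}; the rigorous results
concern the Boltzmann--Grad limit \cite{MS} and the K-property of a compact
factor \cite{TZ}. We know of no proof of \eqref{eq:mix} for a gas that is not
periodic. Our main result shows that periodicity is not needed.

\begin{thm}\label{thm:main}
For every $\rho$ there is $L_0(\rho)$ such that the following holds whenever
$r\le d_0/L_0(\rho)$ and \textup{(F)} is satisfied. There is a function $a_t$ with
\[
ct\le a_t\le t^{1+o(1)}\quad(t\to\infty),\qquad\int^\infty\frac{dt}{a_t}=\infty,
\]
such that \eqref{eq:mix} holds for all bounded, compactly supported, almost
everywhere continuous $f,g:\mathcal M\to\R$. Moreover the flow is conservative
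and ergodic.
\end{thm}

The theorem applies to each individual configuration. No stationarity,
repetitivity or recurrence is assumed. As in \cite{PT}, the supports of $f$ and
$g$ may contain points that never collide.

\begin{cor}\label{cor:quasi}
Let $\mathcal P_0$ be a periodic set or a cut-and-project set, such as the vertex
set of a Penrose tiling, or let it differ from such a set in finitely many
points. For all small enough $r$, the conclusions of Theorem~\ref{thm:main} hold
for $\mathcal P_0$, and for every set obtained by moving each point of
$\mathcal P_0$ by at most $r/2$.
\end{cor}

Two limitations should be noted. The scatterers are small discs, whereas
\cite{PT} allows general convex ones. Also, we do not obtain an explicit
equivalent of $a_t$. The periodic case shows that under our hypotheses it can be
of order $t\log t$, so the term $o(1)$ cannot be dropped.

The proof has two main ingredients.
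\begin{enumerate}
\item A coding of the flow by paths in a graph on $\Z^2$ which commutes with time
reversal and is as close to Markov as we wish (Proposition~\ref{prop:code}). It
is a time-symmetric relative of Young's construction \cite{Y}, and rests on a
growth lemma of the classical kind \cite{CM}. It leads to an exact renewal
equation with a \emph{symmetric} kernel (Lemma~\ref{lem:renewal}), by an
expansion in the spirit of Lalley's regenerative representation of Gibbs states
\cite{La}.
\item A local limit theorem which compares the flow with a reversible random walk,
with an error $O(t^{-21/20})$ (Proposition~\ref{prop:llt}). Estimates on quadratic
forms replace Fourier analysis in space. As in \cite{SV07,PT}, long flights are
controlled by a bound on the probability of two of them. Mixing then follows from
a ratio limit theorem for the walk (Proposition~\ref{prop:ratio}), a quantitative
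form of Orey's theorem \cite{O} obtained with Moser's logarithmic estimate
\cite{Mo}.
\end{enumerate}

Sections~\ref{sec:code} and~\ref{sec:state} state the technical results.
Section~\ref{sec:main} deduces Theorem~\ref{thm:main} from them.
Sections~\ref{sec:ren}--\ref{sec:ratio} prove the statements of
Section~\ref{sec:state}. Sections~\ref{sec:growth} and~\ref{sec:proofcode}, which
contain the billiard geometry, prove those of Section~\ref{sec:code}.

\paragraph{Notation}
We rescale so that $r=1$ and put $L=d_0$. Positive constants $C,c$ may change from
line to line and depend on the parameters fixed so far. They do not depend on the
disc or site under consideration. On $\Z^2$, $|x|$ is the maximum norm, a box is a
square subset, and $x\sim y$ means nearest neighbours.

\section{Long flights and coding of the flow}\label{sec:code}

\subsection{Notations}
Along an orbit, the $j$-th collision takes place at the point $q_j$ of the disc
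$O_j$. The outgoing velocity $\vec v_j$ makes an angle $\varphi_j$ with the
normal. Flight $j$ goes from $q_j$ to $q_{j+1}$ and has length $\tau_j$. If the
orbit starts between two collisions, $q_0$ is its initial position. Orbits with a
tangency or an infinite flight form a null set and are discarded. Let $M_O$ be the
set of collision states on $O$ and $\mu=\cos\varphi\,dq\,d\varphi$ the invariant
measure of the collision map, so that $d\nu=d\mu\,dt$.

For each \emph{site} $x\in\Z^2$ choose a disc $O^x$ with centre within $\rho L$ of
$10\rho Lx$, and a nearest other disc $\hat O^x$. All these discs are distinct.

\begin{lemma}[Long flights]\label{lem:long}
Fix $q_0\in\Omega$ and let $|\cdot|$ be the angular measure on the directions with
$\tau_0\ge1$. Uniformly in $q_0$, $\ell\ge1$ and $i\ne j$ in $\mathbb N_0$,
\[
|\{\tau_j>\ell\}|\le C\ell^{-1},\qquad
|\{\tau_i>\ell,\ \tau_j>\ell\}|\le C\ell^{-5/4}.
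\]
\end{lemma}

\subsection{Marks}
A \emph{system of marks} is a measurable rule that singles out, on each orbit,
some of the collisions with the discs $O^x$. It comes with a countable directed
graph on $\Z^2$, whose edges label the pieces of orbit between consecutive marks.
Marks and labels commute with time shifts and with time reversal.

A path $w$ in the graph has $|w|$ edges, endpoints $w_-,w_+$ and reversal
$\bar w$. Let $[w]$ be the set of marked collision states whose next pieces are
labelled by $w$. For the empty path at $x$ this is the set of all marks at $x$,
and its measure is denoted by $\pi_x$. If almost every orbit has infinitely many
marks in both time directions, then
\begin{equation}\label{eq:stat}
\mu[\bar w]=\mu[w],\qquad\sum_{w_-=x,\ |w|=n}\mu[w]=\pi_x .
\end{equation}

\begin{prop}[Coding]\label{prop:code}
Let $\omega_0\ge2$. There is $c_*>0$ such that for every $\eps\in(0,1)$ there are
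a system of marks, and numbers $T(w)=T(\bar w)\ge|w|$ vanishing on empty paths,
with the following properties. The constants $C,c$ may depend on $\eps$.
\begin{itemize}
\item[(a)] For all discs $O$ and all $i,n\ge0$, the states of $M_O$ with no mark
among the collisions $i,\dots,i+n$ have measure at most $Ce^{-n^c}$.
\item[(b)] All paths have positive measure, and $c\le\pi_x\le C$. If $x\sim y$,
there is an edge $e$ from $x$ to $y$ with $\mu[e]\ge c$ and $T(e)\le C$.
\item[(c)] If $u_+=v_-=x$ then
$\big|\log\big(\pi_x\mu[uv]/(\mu[u]\mu[v])\big)\big|\le\eps$. If $e,e'$ are edges,
then
\[
\Big|\log\frac{\mu[ewe']\,\mu[w]}{\mu[ew]\,\mu[we']}\Big|
+|T(ewe')+T(w)-T(ew)-T(we')|\le\eps^{|w|+1}.
\]
\item[(d)] On $[w]$, the time taken to run through $w$ is within $\eps$ of $T(w)$.
Two orbits in $[e]$ hit the same discs while running through $e$, and
$\sum_j|q_j-q'_j|\le\eps$ over these collisions. An orbit is determined by its
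bi-infinite path.
\item[(e)] For each $x$ there are disjoint pairs $(e,e')$ of edges starting at $x$,
with $e_+=e'_+$ and $c_*\le T(e')-T(e)\le1/\omega_0$, such that
$\sum\min(\mu[e],\mu[e'])\ge c_*\pi_x$.
\end{itemize}
\end{prop}

\section{Statements of the local limit theorem and of the ratio limit theorem}
\label{sec:state}

Fix $\omega_0$, and a system of marks with $\eps$ small enough in terms of
$\omega_0$. We write $C_*$ for constants that depend only on $\omega_0$. A function
$F$ on paths defines a matrix $F(x,y)=\sum_{w_-=x,w_+=y}F(w)$, and $\pi$ is a
diagonal matrix. The pairing $\langle\phi,\psi\rangle=\sum_x\phi(x)\psi(x)$ is
bilinear. Let $U_z$ be the matrix of $\mu[w]e^{-zT(w)}$, empty paths included.

\begin{lemma}[Renewal equation]\label{lem:renewal}
For nonempty $w$ there are functions $h_w=h_{\bar w}$, analytic on
$|z|<\omega_0+1$ and real for real $z$, with $|h_w|\le C_*\eps|w|$, and $h_w=0$ if
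$|w|=1$, such that
\[
Q_z(w)=2^{-|w|}\mu[w]e^{-zT(w)+h_w(z)},\qquad A_z=\pi-Q_z
\]
satisfy $\sum_{w_-=x}Q_0(w)=\pi_x$ and, for $\Re z>0$,
\begin{equation}\label{eq:renewal}
2A_z^{-1}=\pi^{-1}U_z\pi^{-1}+\pi^{-1}\quad\text{on }\ell^2(\Z^2).
\end{equation}
\end{lemma}

Put $\bar Q(w)=(2/3)^{|w|}\mu[w]$, and regard $\bar Q$ as a measure on nonempty
paths. By Cauchy's estimates, for $|z|\le\omega_0$, $\Re z\ge0$ and $k\le2$,
\begin{equation}\label{eq:Qder}
|\partial_z^kQ_z(w)|\le CT(w)^ke^{-T(w)\Re z}\,\bar Q(w).
\end{equation}
Moreover $\partial_zQ_z(w)|_{z=0}=-s_wQ_0(w)$, where
$s_w=T(w)-h_w'(0)\in[T(w)/2,2T(w)]$.

For $f\ge0$ bounded, measurable and compactly supported, let $\sigma_f^+$ be the
image of $f\nu$ under the map giving the site $x$ of the next mark and the time $s$
until it. Define $\sigma_f^-$ likewise with the previous mark.

\begin{lemma}[Tails]\label{lem:tails}
Let $B$ be a box of side $R\ge1$, let $K\subset\mathcal M$ be compact and let
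$\ell\ge2$. Then
\begin{gather}
\bar Q(w_-\in B,\ T>\ell)\le
\begin{cases}CR^2/\ell^2,&\ell\le R,\\ C(\log\ell)^CR/\ell,&\ell\ge R,\end{cases}
\label{eq:flux}\\
\bar Q(w_-=x,\ T>\ell,\ |w_+-x|\le c\ell)\le C\ell^{-6/5},\label{eq:echo}\\
\sigma_f^\pm(s>\ell)\le C(\log\ell)^C/\ell,\qquad
\sigma_f^\pm(s>\ell,\ |x|\le c\ell)\le C\ell^{-6/5},\label{eq:ends}\\
\nu\big(K\cap\Phi_{-\ell}K\cap\{\text{at most one mark during }[0,\ell]\}\big)
\le C\ell^{-6/5}.\label{eq:few}
\end{gather}
\end{lemma}

We now define the random walk. The weights $Q_0$ are positive and symmetric, and
by Proposition~\ref{prop:code}(b)
\begin{equation}\label{eq:E}
\cE(\phi):=\langle\bar\phi,A_0\phi\rangle
=\frac12\sum_wQ_0(w)|\phi(w_+)-\phi(w_-)|^2\ge c\sum_{x\sim y}|\phi(x)-\phi(y)|^2 .
\end{equation}
Let $\upsilon_w$ be the uniform probability on $\{x:|x-w_-|\le T(w)\}$, and put
\[
D(x)=\sum_wQ_0(w)\,s_w\,\upsilon_w(x).
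\]
By \eqref{eq:flux}, the paths with $\ell<T\le2\ell$ contribute at most $C/\ell$.
Together with Proposition~\ref{prop:code}(b) this gives $c\le D\le C$. Let
$p_t(x,y)$ be the symmetric heat kernel of the random walk with generator
$-D^{-1}A_0$. Its Laplace transform is $(A_0+zD)^{-1}$. We write $p_t=p_t(0,0)$.

\begin{prop}[Ratio limit theorem]\label{prop:ratio}
We have $t^{-1-o(1)}\le p_t\le C/t$ and $\int^\infty p_t\,dt=\infty$. For all $x,y$,
$p_t(x,y)/p_t\to1$. For large $t$, uniformly in $x,y$,
\[
p_t(x,y)\le C(1+|x|)^{1/4}(1+|y|)^{1/4}p_t .
\]
\end{prop}

Given $f,g$ as above, define a positive measure on $[0,\infty)$ by
\[
\cC_{f,g}=\sum_w\frac{\mu[w]}{\pi_{w_-}\pi_{w_+}}\,
\sigma^+_f(w_-,\cdot)*\delta_{T(w)}*\sigma^-_g(w_+,\cdot),
\]
where empty paths are counted twice. Put $\hat f_z(x)=\int e^{-zs}\sigma_f^+(x,ds)$
and $\hat g_z(x)=\int e^{-zs}\sigma_g^-(x,ds)$. By \eqref{eq:renewal}, the Laplace
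transform of $\cC_{f,g}$ is $2\langle\hat f_z,A_z^{-1}\hat g_z\rangle$.

\begin{prop}[Local limit theorem]\label{prop:llt}
Let $\chi$ be continuous, with $\chi(s)=O(s^{-2})$ and with Fourier transform
supported in $[-\omega_0/2,\omega_0/2]$. Then
\[
\int\chi(t-s)\frac{s^2}{t^2}e^{1-s/t}\,\cC_{f,g}(ds)
=2\int\chi\ \sum_{x,y}\hat f_0(x)p_t(x,y)\hat g_0(y)+O(t^{-21/20}).
\]
\end{prop}

By \eqref{eq:ends} and the bound $|x|\le C(1+s)$, the measures $\hat f_0,\hat g_0$
have a finite moment of order $1/4$. So Proposition~\ref{prop:ratio} and dominated
convergence show that the right hand side is
\begin{equation}\label{eq:rhs}
2p_t\Big(\int\chi\int f\,d\nu\int g\,d\nu+o(1)\Big).
\end{equation}

\section{Proof of mixing for the Lorentz gas (Theorem~\ref{thm:main})}
\label{sec:main}

By linearity and approximation from above and below, we may assume that $f,g$ are
nonnegative and continuous on $\mathcal M$, with compact support. Put
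$C_t(f,g)=\int f\cdot g\circ\Phi_t\,d\nu$. For $\chi\ge0$ continuous with compact
support, put
\[
I_t(\chi,f,g)=\int\chi(t-u)C_u(f,g)\,du .
\]

\begin{lemma}\label{lem:smooth}
Let $\delta>0$. If $\omega_0$ is large enough, and then $\eps$ is small enough,
\[
\limsup_{t\to\infty}\Big|\frac{I_t(\chi,f,g)}{2p_t}
-\int\chi\int f\,d\nu\int g\,d\nu\Big|\le\delta .
\]
\end{lemma}

\begin{proof}
Let $f^\pm,g^\pm,\chi^\pm$ be the suprema and infima of $f,g,\chi$ over balls of a
small radius $\delta'$. Choose $\chi_-\le\chi^-$ and $\chi_+\ge\chi^+$ which are
$O(s^{-2})$, have compactly supported Fourier transforms, and have integrals within
$\delta'$ of those of $\chi^\mp$ and $\chi^\pm$. To obtain them, convolve with a
Fej\'er kernel and add or subtract a small multiple of
$\sin^2s/s^2+\sin^2(s+1)/(s+1)^2$. Take $\omega_0$ so large that
Proposition~\ref{prop:llt} applies to $\chi_\pm$, and $\eps\ll\delta'$.

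By \eqref{eq:few}, orbit segments with at most one mark contribute $O(t^{-6/5})$ to
$I_t$, which is $o(p_t)$. A segment containing a mark starts inside an edge $e$,
runs through a path $w$ (possibly empty), and ends inside an edge $e'$. By
Proposition~\ref{prop:code}(c),
\[
\mu[ewe']=e^{O(\eps)}\mu[e]\,\frac{\mu[w]}{\pi_{w_-}\pi_{w_+}}\,\mu[e'] .
\]
By (d), $w$ takes time $T(w)+O(\eps)$. Also by (d), two orbits in $[e]$ can be
matched affinely, flight by flight. Matched points are $O(\eps)$-close in position,
velocity and time to either end of $e$, and the change of time has derivative
$1+O(\eps)$. The constants here are absolute. We may therefore replace the first and
last pieces of the segment by independent samples from $[e]$ and $[e']$, at the cost
of replacing $f,g,\chi$ by $f^\pm,g^\pm,\chi^\pm$.

The result is the integral of $\chi^\pm(t-\cdot)$ against $\cC_{f^\pm,g^\pm}$, except
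that empty paths are counted once. The same comparison, read backwards, bounds the
contribution of the empty paths by that of segments with exactly one mark. This is
$O(t^{-6/5})$ by \eqref{eq:few}. Hence, up to $o(p_t)$, $I_t$ lies between the two
numbers
\[
e^{\pm O(\eps)}\int\chi^\pm(t-s)\,\cC_{f^\pm,g^\pm}(ds).
\]
On the support of $\chi^\pm(t-\cdot)$ we have $(s/t)^2e^{1-s/t}\to1$. Insert this
factor, replace $\chi^\pm$ by $\chi_\pm$, and apply \eqref{eq:rhs}. For $\delta'$
small the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\chi_0,f_0,g_0$ with integrals $1$ and put $a_t=1/I_t(\chi_0,f_0,g_0)$. The walk
in Lemma~\ref{lem:smooth} depends on $\delta$, but one walk serves for both triples
$(\chi,f,g)$ and $(\chi_0,f_0,g_0)$. Taking the quotient and letting $\delta\to0$,
\begin{equation}\label{eq:I}
a_tI_t(\chi,f,g)\to\int\chi\int f\,d\nu\int g\,d\nu .
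\end{equation}
With $\delta=1/2$ we see that $a_t$ is comparable to $1/p_t$ for one walk. So the
bounds on $a_t$ follow from Proposition~\ref{prop:ratio}.

Choose continuous compactly supported $g_1,g_2\ge0$, with $g_1=1$ wherever the
position is within $1$ of the support of $g$, and $g_2\circ\Phi_s\ge g_1$ for
$|s|\le1$. Given $\delta>0$, we have $|g\circ\Phi_s-g|\le\delta g_1$ for $|s|$ small.
If $\chi$ is a probability density supported near $0$, it follows that
\[
|C_t(f,g)-I_t(\chi,f,g)|\le\delta C_t(f,g_1)\le\delta I_t(\chi,f,g_2).
\]
With \eqref{eq:I}, this proves \eqref{eq:mix}.

It remains to prove conservativity and ergodicity. Let $f$ and $g$ be the indicators
of the points at most one time unit before, respectively after, a mark at the site
$0$. Apply \eqref{eq:rhs} with some $\chi\ge0$ and integrate in $t$. We find that
$\cC_{f,g}$ has infinite mass, that is, $\sum_{w_\pm=0}\mu[w]=\infty$.

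Let $E$ be the set of marks at $0$ with no later mark at $0$. The sets ``$w$ followed
by $E$'', with $w_\pm=0$, are disjoint. By Proposition~\ref{prop:code}(c) they have
measure at least $c\mu[w]\mu(E)$. Hence $\mu(E)=0$. Every site can be reached from $0$,
so (c) now shows that almost every orbit has infinitely many marks at $0$. Finally, let
$S$ be the return map to these marks. For cylinder sets $E_1,E_2$ and large $n$, (c)
gives $\mu(E_1\cap S^{-n}E_2)\ge c\mu(E_1)\mu(E_2)$. By (d) the cylinders generate, so
$S$ is ergodic. Therefore the flow is conservative and ergodic.
\end{proof}

\section{Proof of the renewal equation and of the tail bounds
(Lemmas~\ref{lem:renewal} and~\ref{lem:tails})}\label{sec:ren}

\begin{proof}[Proof of Lemma~\ref{lem:renewal}]
Let $|z|<\omega_0+1$ and $P(w)=\mu[w]e^{-zT(w)}(\pi_{w_-}\pi_{w_+})^{-1/2}$, so that
$P=1$ on empty paths. Put
\[
\Psi(ewe')=\log P(ewe')+\log P(w)-\log P(ew)-\log P(we').
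\]
By Proposition~\ref{prop:code}(c), $|\Psi(u)|\le\eps_1^{|u|-1}$ with
$\eps_1=(\omega_0+2)\eps$. For $w=e_1\cdots e_n$, telescoping gives
\[
P(w)=\prod_iP(e_i)\prod_Ie^{\Psi(w_I)},
\]
where $I$ runs over the subintervals of $\{1,\dots,n\}$ with at least two elements.
Write $e^\Psi=1+(e^\Psi-1)$ and expand. In each term, cut $w$ at the vertices that
are interior to no chosen $w_I$. This gives
\[
P(w)=\sum_{w=w_1\cdots w_j}K(w_1)\cdots K(w_j),\qquad K(w)=k(w)\prod_iP(e_i),
\]
the sum being over decompositions into nonempty paths. Here $k=1$ on edges. In
general $k(w)$ is the sum of $\prod(e^{\Psi(w_I)}-1)$ over the families of intervals
that cover all $n-1$ interior vertices. For such a family $\sum(|I|-1)\ge n-1$, so
\[
|k(w)|\le(8\eps_1)^{n-1}\prod_I\big(1+2\cdot8^{1-|I|}\big)\le(11\eps_1)^{n-1}.
\]

The weights $K$ need not be positive at $z=0$. We therefore define
\[
Y(w)=\sum_{w=w_1\cdots w_j}2^{-j}K(w_1)\cdots K(w_j).
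\]
Let $y_l=Y(e_1\cdots e_l)/\prod_{i\le l}P(e_i)$ and $y_0=1$. Then
\[
2y_l=y_{l-1}+\sum_{i=2}^ly_{l-i}\,k(e_{l-i+1}\cdots e_l).
\]
By induction $|2y_l/y_{l-1}-1|\le\sum_{i\ge2}(33\eps_1)^{i-1}\le1/3$. Hence
$Y(w)=2^{-n}P(w)e^{h_w(z)}$ with $h_w$ as stated, and we put
$Q_z(w)=(\pi_{w_-}\pi_{w_+})^{1/2}Y(w)$. The construction commutes with reversal.

A decomposition into $j$ parts can be grouped into consecutive blocks in $2^{j-1}$
ways. Thus, for nonempty $w$,
\begin{equation}\label{eq:Y}
\tfrac12P(w)=\sum_{w=w_1\cdots w_j}Y(w_1)\cdots Y(w_j).
\end{equation}
Since $n$ has $2^{n-1}$ compositions, \eqref{eq:stat}, \eqref{eq:Y} and induction give
$\sum_{w_-=x,|w|=n}Q_0(w)=2^{-n}\pi_x$. Now sum over $n$.

Finally let $\Re z>0$. By \eqref{eq:stat} and Schur's test, $|Y|$ and $|P|$ define
bounded matrices. Identity \eqref{eq:Y} then says that the inverse of $1-Y$ is
$(1+P)/2$, where $P$ includes the empty paths. This is \eqref{eq:renewal}.
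\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tails}]
We regard $\bar Q$ as a measure on orbit segments running between two marks. Let $N$
be the number of flights in such a segment. If $N>k$, then either $|w|>\sqrt k$, or
there is a gap of about $\sqrt k$ collisions between marks. So
Proposition~\ref{prop:code}(a) gives $\bar Q(w_-=x,N>k)\le Ce^{-k^c}$.

The same bound holds under $\nu|_K$ for the number of flights before the second mark.
Indeed, the points with $\tau_0>\lambda$ have measure $O(1/\lambda)$, the others first
hit one of $O(\lambda^2)$ discs, and we may take $\lambda=e^{k^{c'}}$ with $c'$ small.
In all the estimates we may therefore assume that $N\le k:=(\log\ell)^C$. We may also
assume that $\ell$ is large.

Lemma~\ref{lem:long} can be integrated over $q_0$ to give bounds for $\mu|_{M_O}$ and
for $\nu|_K$. (Points of $K$ with $\tau_0<1$ are first moved by $\Phi_1$.) A segment of
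duration more than $\ell-1$ has a flight longer than $\ell/(2k)$. This gives the first
bound in \eqref{eq:ends}. Put $\ell'=\ell^{0.99}$. If at most one flight is longer than
$\ell'$, then the endpoints of the segment are at distance at least $\ell/2$. Two such
flights have measure at most $Ck^2\ell'^{-5/4}\le C\ell^{-6/5}$. This gives
\eqref{eq:echo}, \eqref{eq:few} and the second bound in \eqref{eq:ends}.

For \eqref{eq:flux} we use the following remark. A point of an orbit belongs to at most
$n$ of its segments with $n$ edges. So if every segment in an event spends time at least
$\lambda$ in a set $E\subset\mathcal M$, then the event has $\bar Q$-measure at most
$C\nu(E)/\lambda$.

Let $\ell\le R$. The first flight longer than $\ell'$ starts within $\ell$ of the
initial point, hence in a fixed ball of radius $CR$. Either it is longer than $\ell/2$,
or a later flight is longer than $\ell'$. Apply the remark to the first $\ell/4$,
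respectively $\ell'/2$, time units of this flight. Lemma~\ref{lem:long} gives the bound
$CR^2(\ell^{-2}+k\ell'^{-9/4})\le CR^2\ell^{-2}$.

Let $\ell\ge R$. If $\ell\le C'kR$, the claim follows from the case $\ell=R$. Otherwise
there is a flight of length at least $\ell/(2k)\ge C'R/2$. For $C'$ large, the segment
leaves a fixed ball of radius $CR$ containing the discs $O^x$, $x\in B$, before the
midpoint of that flight. During the last four time units before it first does so, it
spends time at least $1$ in the set $E$ defined as follows: the position is within $4$ of
the boundary circle, $\tau_0\ge1$, and $\tau_j\ge\ell/(4k)$ for some $j\le k$. By
Lemma~\ref{lem:long}, $\nu(E)\le CRk^2/\ell$.
\end{proof}

\section{Proof of the local limit theorem (Proposition~\ref{prop:llt})}\label{sec:llt}

Throughout, $t$ is large and $z=1/t+i\omega$ with $|\omega|\le\omega_0/2$. We write
$X\preceq Y$ if $X\le(\log t)^CY$. Put
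\[
\|\phi\|_z^2=\cE(\phi)+|z|\,\|\phi\|_2^2,\qquad A_z^0=A_0+zD,\qquad
G_z=A_z^{-1},\qquad G_z^0=(A_z^0)^{-1}.
\]
For a matrix $A$ we let $\|A\|_z$ be the norm of the form $\langle\phi,A\psi\rangle$ with
respect to $\|\cdot\|_z$. Resolvents are measured as operators from the dual norm to
$\|\cdot\|_z$.

The effective resistance between two points of a box $B\subset\Z^2$ of side $R$ is at
most $C\log(2+R)$. That is,
\begin{equation}\label{eq:res}
\max_{x,y\in B}|\phi(x)-\phi(y)|^2\le C\log(2+R)\sum_{x\sim y\text{ in }B}
|\phi(x)-\phi(y)|^2 .
\end{equation}
Tile $\Z^2$ by boxes of side $\lceil|z|^{-1/2}\rceil$. By \eqref{eq:res} and
\eqref{eq:E}, $\sum_B\max_B|\phi|^2\preceq\|\phi\|_z^2$. In particular the dual norm of a
vector is $\preceq$ its $\ell^1$ norm. By \eqref{eq:flux} and Cauchy--Schwarz we also get,
for $1\le\ell\le t^2$,
\begin{equation}\label{eq:form}
\sum_{T(w)>\ell}\bar Q(w)|\phi(w_-)|\,|\psi(w_+)|\preceq
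\big(\ell^{-2}|z|^{-1}+\ell^{-1}|z|^{-1/2}\big)\|\phi\|_z\|\psi\|_z .
\end{equation}
Below, sums over $w$ are estimated by applying \eqref{eq:form} to dyadic ranges of $T$.
For $T>t^2$ we have $T^2e^{-T/t}\le1$, so these paths are covered by the case $\ell=t^2$.

\subsection{Resolvent estimates}

\begin{sublemma}\label{sub:form}
$\|A_z-A_z^0\|_z\preceq|z|^{1/16}$ and $\|A_z'-D\|_z\preceq|z|^{-15/16}$.
\end{sublemma}

\begin{proof}
Let $\|\phi\|_z=\|\psi\|_z=1$ and $S=1+|z|^{-1/8}$. We have
\[
\langle\phi,(A_z'-D)\psi\rangle=-\sum_w\Big(Q_z'(w)\phi(w_-)\psi(w_+)
+Q_0(w)s_w\sum_x\upsilon_w(x)\phi(x)\psi(x)\Big).
\]
Consider first $T(w)>S$. By \eqref{eq:Qder} and \eqref{eq:form}, the first terms
contribute $\preceq S^{-1}|z|^{-1}+|z|^{-1/2}$. These paths contribute at most $C/S$ to
$D$, so the second terms contribute at most $CS^{-1}|z|^{-1}$.

Now let $T(w)\le S$. Replacing $Q_z'(w)$ by $-s_wQ_0(w)$ costs
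$C|z|S^2\|\phi\|_2\|\psi\|_2\le CS^2$. The points $w_+$ and $x$ lie in the box of radius
$CS$ around $w_-$. On that box the oscillation of $\phi$ is at most $CS^{1/2}$ times the
square root of its nearest neighbour energy there, and likewise for $\psi$. Each site lies
in $O(S^2)$ of these boxes. So replacing $\phi(w_-)\psi(w_+)$ by $\phi(x)\psi(x)$ costs at
most
\[
CS^{7/2}\big(\cE(\phi)^{1/2}\|\psi\|_2+\|\phi\|_2\cE(\psi)^{1/2}\big)
\le CS^{7/2}|z|^{-1/2}.
\]
All these errors are $\preceq|z|^{-15/16}$.

The first estimate is proved in the same way, with every error multiplied by $|z|$. One
uses $|Q_z-Q_0+zs_wQ_0|\le C|z|^2T^2\bar Q$ for $T\le S$, and
$|Q_z-Q_0|\le C\min(|z|T,1)\bar Q$ for $T>S$.
\end{proof}

\begin{sublemma}\label{sub:res}
We have $\|G_z^0\|\le C$ and $\|G_z\|\le Ct^{1/50}$. If $|z|\le t^{-1/100}$, then
$\|G_z\|\le C$ and $\|G_z-G_z^0\|\preceq|z|^{1/16}$.
\end{sublemma}

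\begin{proof}
Since $\Re z>0$, we have $|\langle\bar\phi,A_z^0\phi\rangle|\ge c\|\phi\|_z^2$. This bounds
$G_z^0$. For $|z|\le t^{-1/100}$ the claims follow from Sublemma~\ref{sub:form} and a
Neumann series. For the other $z$ it suffices to prove
\begin{equation}\label{eq:gap}
\Re\langle\bar\phi,A_z\phi\rangle\ge c|z|^2\|\phi\|_2^2,
\end{equation}
because $\|\phi\|_z\le C\|\phi\|_2$.

By Taylor's formula for $h_w$,
$|Q_z(w)-Q_0(w)e^{-zs_w}|\le C_*\eps|z|^2|w|\bar Q(w)$. Using \eqref{eq:stat}, symmetry and
$|e^{-zs_w}|\le1$, we obtain
\[
\Re\langle\bar\phi,A_z\phi\rangle\ge\frac12\sum_wQ_0(w)
\big|\phi(w_-)-e^{-zs_w}\phi(w_+)\big|^2-C_*\eps|z|^2\sum_x\pi_x|\phi(x)|^2 .
\]
Let $(e,e')$ be a pair from Proposition~\ref{prop:code}(e), going from $x$ to $y$, and let
$\delta=T(e')-T(e)$. On edges $s_e=T(e)$ and $Q_0(e)=\mu[e]/2$. Moreover
\[
(1-e^{-z\delta})\phi(x)=\big(\phi(x)-e^{-zT(e')}\phi(y)\big)
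-e^{-z\delta}\big(\phi(x)-e^{-zT(e)}\phi(y)\big),
\]
and $|1-e^{-z\delta}|\ge c_*|z|/4$ since $|z\delta|\le1$. So the first sum is at least an
absolute constant times $c_*^3|z|^2\sum_x\pi_x|\phi(x)|^2$. As $c_*$ does not depend on
$\eps$, \eqref{eq:gap} holds for $\eps$ small.
\end{proof}

Put $\ell_1=t^{5/6}$ and $\Xi(x)=\min(1,2|x|/(c\ell_1))$, with $c$ the smaller of the
constants in \eqref{eq:echo} and \eqref{eq:ends}.

\begin{sublemma}\label{sub:loc}
We have $\|G_z\hat g_z\|_z\preceq t^{1/50}$ and
$\|\Xi\,G_z\hat g_z\|_z\preceq t^{2/50-1/6}$. The same holds for $\hat f_z$.
\end{sublemma}

\begin{proof}
The first bound follows from Sublemma~\ref{sub:res}. For the second, write
\[
\Xi G_z\hat g_z=G_z\big(\Xi\hat g_z+[A_z,\Xi]G_z\hat g_z\big).
\]
By \eqref{eq:ends}, $\|\Xi\hat g_z\|_1\preceq1/\ell_1$. So it suffices to prove
$\|[A_z,\Xi]\|_z\preceq t^{-1/6}$. Write $\nabla_w\phi=\phi(w_+)-\phi(w_-)$. By the symmetry
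of $Q_z$,
\[
\langle\phi,[A_z,\Xi]\psi\rangle=\frac12\sum_wQ_z(w)\,\nabla_w\Xi\,
\big(\psi(w_-)\nabla_w\phi-\phi(w_-)\nabla_w\psi\big).
\]
By the triangle inequality and \eqref{eq:stat},
$\sum_{|w|=n}\mu[w]|\nabla_w\phi|^2\le n^2\sum_e\mu[e]|\nabla_e\phi|^2$. Hence
$\sum\bar Q(w)|\nabla_w\phi|^2\le C\cE(\phi)$. Next,
$|\nabla_w\Xi|\le C\min(1,T(w)/\ell_1)$. So the proof of \eqref{eq:form} gives
\[
\sum_w\bar Q(w)|\nabla_w\Xi|^2|\psi(w_-)|^2\preceq
\big(\ell_1^{-2}|z|^{-1}+\ell_1^{-1}|z|^{-1/2}\big)\|\psi\|_z^2
\le2t^{-1/3}\|\psi\|_z^2 .
\]
Cauchy--Schwarz completes the proof.
\end{proof}

\subsection{Concluding the proof of Proposition~\ref{prop:llt}}

Let $\Theta(z)=\langle\hat f_z,G_z\hat g_z\rangle$ and
$\Theta_0(z)=\langle\hat f_0,G_z^0\hat g_0\rangle$. We claim that
\begin{equation}\label{eq:Theta}
\int_{|\omega|\le\omega_0/2}|\Theta''(z)-\Theta_0''(z)|\,d\omega\preceq t^{15/16}.
\end{equation}
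Dropping the index $z$,
\begin{align*}
\Theta''={}&2\langle\hat f,GA'GA'G\hat g\rangle-\langle G\hat f,A''G\hat g\rangle
+\langle\hat f'',G\hat g\rangle+\langle G\hat f,\hat g''\rangle\\
&+2\langle\hat f',G\hat g'\rangle-2\langle\hat f',GA'G\hat g\rangle
-2\langle\hat f,GA'G\hat g'\rangle .
\end{align*}
By \eqref{eq:ends}, $\|\hat f'\|_1\preceq1$ and $\|\hat f_z-\hat f_0\|_1\preceq|z|$, and
likewise for $g$. By Sublemma~\ref{sub:form}, $\|A'\|_z\preceq|z|^{-1}$.

\emph{The second line.} It is $\preceq t^{2/50}|z|^{-1}$, with integral
$\preceq t^{2/50}$.

\emph{The first term.} We compare it with
$\Theta_0''=2\langle\hat f_0,G^0DG^0DG^0\hat g_0\rangle$. For $|z|\le t^{-1/100}$ the
difference is $\preceq|z|^{-2+1/16}$, with integral $\preceq t^{15/16}$. For the other $z$
both are $\preceq t^{4/50}$.

\emph{The term with $A''$.} By \eqref{eq:Qder} it is bounded by a constant times
\[
\sum_w\bar Q(w)T^2e^{-T/t}\,|G\hat f(w_-)|\,|G\hat g(w_+)| .
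\]
We split the paths into three classes and use Sublemma~\ref{sub:loc}.
\begin{itemize}
\item Paths with $T\le\ell_1$ contribute
$\preceq(|z|^{-1}+\ell_1|z|^{-1/2})t^{2/50}$, by \eqref{eq:form}.
\item Paths with $T>\ell_1$ and $|w_+-w_-|\le c\ell_1$ contribute
$\preceq t^{4/5}|z|^{-1}t^{2/50}$, by \eqref{eq:echo} and Schur's test.
\item For the remaining paths, $\Xi=1$ at one of the endpoints. By \eqref{eq:form} they
contribute $\preceq t|z|^{-1/2}t^{3/50-1/6}$.
\end{itemize}
The integrals of these bounds are $O(t^{9/10})$.

\emph{The terms with $\hat f''$ and $\hat g''$.} We split $\sigma^\pm$ in the same way, into
$\{s\le\ell_1\}$, $\{s>\ell_1,|x|\le c\ell_1\}$ and the rest. By \eqref{eq:ends}, the three
parts of $\hat f''$ have $\ell^1$ norms $\preceq\ell_1$, $t^{4/5}$ and $t$. The last part is
supported where $\Xi=1$. By Sublemma~\ref{sub:loc} these terms are $O(t^{9/10})$. This proves
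\eqref{eq:Theta}.

With $\hat\chi(\omega)=\int e^{-i\omega s}\chi(s)\,ds$, Fourier inversion gives
\[
\int\chi(t-s)s^2e^{-s/t}\,\cC_{f,g}(ds)
=\frac1\pi\int e^{i\omega t}\hat\chi(\omega)\Theta''(1/t+i\omega)\,d\omega .
\]
By \eqref{eq:Theta} we may replace $\Theta$ by $\Theta_0$. For all real $\omega$ we have
$|\Theta_0''|\preceq|z|^{-2}$ and $|\hat\chi(\omega)-\hat\chi(0)|\le C|\omega|^{1/2}$. So
replacing $\hat\chi$ by the constant $\int\chi$ costs $\preceq t^{1/2}$. Now $\Theta_0$ is the
Laplace transform of $s\mapsto\sum\hat f_0(x)p_s(x,y)\hat g_0(y)$. Hence what remains equals
\[
2e^{-1}t^2\int\chi\ \sum_{x,y}\hat f_0(x)p_t(x,y)\hat g_0(y).
\]
Multiplying by $e/t^2$ completes the proof.\qed

\section{Proof of the ratio limit theorem (Proposition~\ref{prop:ratio})}\label{sec:ratio}

By \eqref{eq:E} and $c\le D\le C$, the walk satisfies the two-dimensional Nash inequality
$\|\phi\|_2^4\le C\cE(\phi)\|\phi\|_1^2$. By \cite[Theorem 2.1]{CKS} this implies
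$p_t(x,x)\le C/t$ for all $x,t$. By the spectral theorem $p_t(x,x)$ decreases in $t$, and
$p_t(x,y)^2\le p_t(x,x)p_t(y,y)$. We write $G_\lambda=(A_0+\lambda D)^{-1}$ for $\lambda>0$.

\begin{sublemma}\label{sub:log}
Let $R_1\ge4$, $R_2\ge2R_1$ and $\Sigma=\log(\log R_2/\log R_1)$. There is
$\phi:\Z^2\to[0,1]$, equal to $1$ for $|x|\le R_1$ and to $0$ for $|x|\ge R_2$, with
$\cE(\phi)\le C/\Sigma$. If $\lambda R_2^2\Sigma\le1$, then for every $x_0$ the oscillation of
$\log G_\lambda(x_0,\cdot)$ on $\{|x|\le R_1\}$ is at most $C(\log R_1/\Sigma)^{1/2}$.
\end{sublemma}

\begin{proof}
Take $\phi$ affine in $\log\log|x|$ for $R_1\le|x|\le R_2$. Let $w$ be a path whose endpoint
$x$ closer to $0$ satisfies $2^k\le\max(|x|,R_1)<2^{k+1}$. Then
\[
|\phi(w_+)-\phi(w_-)|\le C(k\Sigma)^{-1}\log(1+2^{-k}T(w)).
\]
By \eqref{eq:flux}, the sum of $\bar Q(w)\log^2(1+2^{-k}T(w))$ over $|w_-|\le2^{k+1}$ is at most
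\[
Ck+C\sum_{j\ge0}(j+1)^2\min\big(1,(k+j)^C2^{-j}\big)\le Ck .
\]
Hence $\cE(\phi)\le C\Sigma^{-2}\sum_k1/k\le C/\Sigma$, where $2^k$ runs from about $R_1$ to
$R_2$.

The function $u=G_\lambda(x_0,\cdot)$ is positive and $(A_0+\lambda D)u\ge0$. We test this
inequality against $\phi^2/u$ and use the identity
\[
\Big(\frac{\phi_x^2}{u_x}-\frac{\phi_y^2}{u_y}\Big)(u_x-u_y)
=(\phi_x-\phi_y)^2-u_xu_y\Big(\frac{\phi_x}{u_x}-\frac{\phi_y}{u_y}\Big)^2 .
\]
Where $\phi_x=\phi_y=1$, the last term is at least $(\log u_x-\log u_y)^2$. So the nearest
neighbour energy of $\log u$ on $\{|x|\le R_1\}$ is at most
$C(\cE(\phi)+\lambda R_2^2)\le C/\Sigma$. Now apply \eqref{eq:res}.
\end{proof}

Letting $R_2\to\infty$, we see that the site $0$ has zero capacity. The walk is therefore
recurrent, that is, $\int^\infty p_t\,dt=\infty$.

For the lower bound, fix a small $\kappa>0$ and take $R_1=\lambda^{-1/2+\kappa}$ and
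$R_2=\lambda^{-1/2}$. Since $G_\lambda(0,0)\ge c$, Sublemma~\ref{sub:log} gives
$G_\lambda(0,x)\ge\lambda^{o(1)}$ for $|x|\le R_1$. So, for $\lambda$ small and any $t$,
\[
\lambda^{-1+3\kappa}\le\sum_xD(x)G_\lambda(0,x)^2=\int_0^\infty se^{-\lambda s}p_s\,ds
\le Ct+\lambda^{-2}p_t .
\]
Choosing $\lambda^{-1+3\kappa}=2Ct$ gives $p_t\ge ct^{-1-O(\kappa)}$. Hence
$p_t\ge t^{-1-o(1)}$.

Let $H_t(x,y)$ be the probability that the walk started at $x$ hits $y$ by time $t/2$. The
Laplace transform of the hitting time is $G_\lambda(y,x)/G_\lambda(y,y)$. Apply
Sublemma~\ref{sub:log} with $\lambda=t^{-1/2}$, $R_2=t^{1/5}$ and $R_1=\max(4,|x|,|y|)$. We find
that $H_t(x,y)\to1$ for fixed $x,y$. We also find that, for large $t$,
\[
H_t(x,y)\ge\tfrac12\exp\big(-C\sqrt{\log R_1}\big)\quad\text{if }R_1\le t^{1/20}.
\]
The strong Markov property and monotonicity give $p_s(x,y)\ge H_t(x,y)p_t(y,y)$ for
$t/2\le s\le t$. Using the strong Markov property once more, and symmetry,
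\[
p_t(x,x)\ge H_t(x,y)\min_{t/2\le s\le t}p_s(y,x)\ge H_t(x,y)^2p_t(y,y).
\]
It follows that $p_t(x,x)\sim p_t$, and then that $p_t(x,y)\sim p_t$. It also follows that
$p_t(y,y)\le C(1+|y|)^{1/2}p_t$ for $|y|\le t^{1/20}$. For larger $|y|$ the same bound holds
because $p_t(y,y)\le C/t\le t^{1/40}p_t$. Cauchy--Schwarz completes the proof.\qed

\section{Growth of fronts and proof of Lemma~\ref{lem:long}}\label{sec:growth}

\subsection{Fronts}
An \emph{initial front} is a family of rays, parametrized by their direction $\gamma_0$ in an
interval of length at most $1$, of one of two kinds. Either the rays leave one point and have
$\tau_0\ge1$, or they leave one disc with a constant angle $\varphi_0$. A \emph{front} $W$ at time
$n$ is the image after $n$ collisions of a subinterval whose rays hit the same $n$ discs. It is
parametrized by the outgoing direction $\gamma_n$. Its size $|W|$ is the length of the range of
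$\gamma_n$, and its density is $\varrho=|d\gamma_0/d\gamma_n|$.

Let $r_j^\mp$ be the radii of curvature just before and after collision $j$, so that $r_0^+$ is
$0$ or $\cos\varphi_0$. Let $s_j=\sin\varphi_j$ be the impact parameter. The mirror equation
\cite[Chapter 3]{CM} gives
\begin{equation}\label{eq:mirror}
\begin{gathered}
r_j^-=r_{j-1}^++\tau_{j-1},\qquad\frac1{r_j^+}=\frac1{r_j^-}+\frac2{\cos\varphi_j},\\
\Lambda_j:=\Big|\frac{d\gamma_j}{d\gamma_{j-1}}\Big|=1+\frac{2r_j^-}{\cos\varphi_j}\ge3,\qquad
\Big|\frac{ds_j}{d\gamma_{j-1}}\Big|=r_j^-+\cos\varphi_j .
\end{gathered}
\end{equation}
Moreover $0\le r_j^+\le1$, $\varphi_j$ is monotone along a front, and
$|dq_j|\le|d\varphi_j|\le|d\gamma_j|\le2|d\varphi_j|$ for $j\ge1$. The product
$\Lambda_1\cdots\Lambda_n$ is a polynomial with nonnegative coefficients, of degree at most one in
each of $r_0^++\tau_0$, $\tau_j$ and $1/\cos\varphi_j$. So the variation of its logarithm is at most
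the sum of the variations of their logarithms.

Cut the range of $\varphi$ into \emph{strips} at the points $\pm(\pi/2-k^{-2})$, $k\ge1$. A front is
\emph{homogeneous} if each of $\varphi_1,\dots,\varphi_n$ stays in one strip. On a strip,
$\log\cos\varphi$ is uniformly H\"older of exponent $1/3$. The oscillations of $q_j$ and $\varphi_j$
on $W$ are at most $3^{j-n}|W|$. Hence homogeneous fronts have bounded distortion:
$\sup\varrho\le C\inf\varrho$.

A \emph{family} is a collection of disjoint homogeneous fronts at the same time, coming from one
initial front. Its mass $\mass$ is its measure in $\gamma_0$. We put $Z=\sum_W\sup_W\varrho$, so that
$\mass\le CZ$. The family evolves by being cut into maximal homogeneous fronts at each collision.

The \emph{margin} $\beta_j$ of flight $j$ is the minimum of $\cos\varphi_j$, $\cos\varphi_{j+1}$,
$1/\tau_j$ and the distance from the flight to the discs other than $O_j,O_{j+1}$. It is a Lipschitz
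function of $(q_j,q_{j+1})$.

\begin{lemma}[Growth]\label{lem:growth}
Consider a family at time $i$, with value $Z_j$ at time $j\ge i$. Then $Z_j\le CZ_i$. The fronts at
time $j+1$ that contain a ray with $\tau_j>\ell$ contribute at most $C\ell^{-1/4}Z_i$ to $Z_{j+1}$. If
the family leaves discs at time $i$, then
\begin{gather}
Z_j\le2^{i-j}Z_i+C_1\mass,\label{eq:growth}\\
\mass(\beta_j<\delta)\le C\delta^{1/3}Z_i\qquad(j>i).\label{eq:margin}
\end{gather}
The last bound also holds for $j=i$ if $\cos\varphi_i\ge\delta$ on the family.
\end{lemma}

\begin{proof}
Let $W$ be a homogeneous front of size $\delta$. We estimate $\sum\sup1/\Lambda$, the sum being over
its homogeneous pieces at the next collision.

The \emph{shadow} of a disc $O$ at distance $d$ from the source is the interval of rays of $W$ that
would hit $O$ if there were no other disc. By \eqref{eq:mirror} it has length comparable to $1/d$,
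unless it is truncated by an end of $W$. If two shadows meet, the nearer disc has the longer
untruncated shadow. So the rays that actually hit $O$ form an interval $W_O$. Call $O$ \emph{shaved} if
an end of $W_O$ is tangent to $O$, and \emph{terminal} otherwise.

Consider the discs hit with $2^k\le d<2^{k+1}$. By (F), the rays that get this far lie in $O(1)$
intervals of length $O(2^{-k})$. So there are $O(2^k)$ such discs.

Between the intervals of two terminal discs lies the full shadow of a disc nearer than both. Hence
there are $O(1)$ terminal discs for each $k$, and at most one in all at distance less than $c/\delta$.
Since $1/\Lambda\le\cos\varphi/(2\tau)$, summing over the strips shows that a terminal disc contributes
at most $C_0/d$, with $C_0$ absolute.

For a shaved disc, let $b_O$ be the length of the range of the impact parameter on $W_O$. Then
$\cos\varphi\le(2b_O)^{1/2}$ on $W_O$, so the disc contributes at most $C2^{-k}b_O^{1/4}$. For a given
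$k$ we have $\sum b_O\le C\min(2^k\delta,1)$. By H\"older's inequality the shaved discs of this range
contribute at most $C\min(\delta,2^{-k})^{1/4}$.

The whole sum is therefore at most $C$, and its part beyond distance $\ell$ is at most $C\ell^{-1/4}$.
If $W$ leaves a disc, the sum is at most $C_0/(L-2)+C\delta^{1/4}\log(4/\delta)$. This is at most $1/2$
for $L$ large and $\delta\le\delta_0$. Fronts of size more than $\delta_0$ contribute at most $C\mass$
to $Z$, by bounded distortion. This proves \eqref{eq:growth} and the first two assertions.

For \eqref{eq:margin}, note that on any front the rays with $\tau>\delta^{-1/3}$ have angular measure
$O(\delta^{1/3})$, by (F). The rays passing within $\delta$ of a tangency with one of the
$O(\delta^{-2/3})$ discs within that distance also have angular measure $O(\delta^{1/3})$. Multiply by
$\sup\varrho$ and sum, at times $j$ and $j-1$.
\end{proof}

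\begin{proof}[Proof of Lemma~\ref{lem:long}]
The directions with $\tau_0\ge1$ split into a bounded number of initial fronts. By (F), any family
satisfies $\mass(\tau_j>\ell)\le CZ_j/\ell$. This gives the first bound. For the second, let $i<j$ and
keep only the fronts at time $i+1$ that contain a ray with $\tau_i>\ell$. By Lemma~\ref{lem:growth} this
family has $Z\le C\ell^{-1/4}$ at all later times.
\end{proof}

\subsection{Connecting fronts to sites}
A front \emph{covers} the pair $(O,O')$ if it leaves $O$ and its rays hit $O'$ with all impact
parameters in $(-1,1)$. A front is \emph{steered} to $(O,O')$ in $n$ steps if it has a subinterval whose
image after $n$ collisions covers $(O,O')$. The next lemma is the main place where the scatterers need to
be small.

\begin{lemma}\label{lem:connect}
Let $L\ge L_0(\rho)$. For each $\delta>0$ there are $n_1$ and $\beta_*>0$ with the following property.
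Every front that leaves a disc, with $|W|\ge\delta$ and $\cos\varphi\ge\delta$, can be steered to some
$(O^x,\hat O^x)$ in at most $n_1$ steps, along flights with margin at least $\beta_*$.

If $x\sim y$, a front covering $(O^x,\hat O^x)$ with $\cos\varphi\ge\delta$ can be steered in the same way
to $(O^y,\hat O^y)$. A front covering $(O^x,\hat O^x)$ can be steered in one step to $(\hat O^x,O^x)$, and
conversely.
\end{lemma}

\begin{proof}
\emph{Step 1: covering a disc.} Let $|W|=\delta\le1$ and $S=100\rho L/\delta$. Suppose that $W$ covers no
disc within distance $S$. We claim that then $\delta<1$, and that for some disc $O$ within distance $S$ the
image of $W_O$ has size at least $4\delta$.

Suppose not. Go through the discs in order of distance. Since none is covered, the rays not yet stopped
always form an interval. A shaved disc has $b_O\le8\delta^2$: this is clear if $\delta=1$, and otherwise
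holds because the image of $W_O$ has size at least $(2b_O)^{1/2}$. Such a disc stops an angle at most
$C_0\delta^2/d$. At distance about $2^k$, at most $C_0(2^k/L)(1+\delta2^k/L)$ discs are hit. Summing over
$L/2\le2^k\le S$, the shaved discs stop in total an angle at most
$C(\rho)L^{-1}\delta^2\log(2/\delta)\le\delta/2$.

A terminal disc would stop all the remaining rays. If $\delta=1$ this is impossible, because shadows have
length $O(1/L)$. If $\delta<1$, the image would have size at least $(L-2)\delta>4\delta$. So an interval of
length $\delta/2$ survives to distance $S$. Its rays sweep a disc of radius $\rho L$, which contains a point
of $\mathcal P$. This contradiction proves the claim.

Keep a central part, of size $\min(2\delta,1)$, of the image given by the claim. Its rays stay away from the
ends of $W_O$, so their margins are bounded below in terms of $\delta$. After $O(\log(2/\delta))$
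repetitions we obtain a front that covers a disc at bounded distance.

\emph{Step 2: steering.} Fix a Delaunay triangulation of $\mathcal P$. Its circumscribed circles have radius
at most $\rho L$ and contain no point of $\mathcal P$ in their interior. So there is $c_0=c_0(\rho)$ such
that all its angles lie in $[2c_0,\pi-2c_0]$ and each edge is at distance at least $c_0L$ from the other
vertices. Nearest neighbour pairs are edges.

Suppose a front covers $(O,O')$. Its reflection from $O'$ takes all directions except those within $O(1/L)$
of the direction from $O$ to $O'$. Let $O''$ be a Delaunay neighbour of $O'$ such that the angle $OO'O''$ is
at most $\pi-c_0$. Such a neighbour always exists. For $L$ large, part of the reflected front covers
$(O',O'')$, and it leaves $O'$ with $\cos\varphi\ge c_0/4$. The corresponding incoming rays stay away from
tangency with $O'$, so their margins are bounded below.

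Once $(O,O')$ is an edge, we may take $O''=O$, or the third vertex of a triangle on $OO'$. By these moves any
directed edge at bounded distance is reached in a bounded number of steps.
\end{proof}

\section{Proof of the coding (Proposition~\ref{prop:code})}\label{sec:proofcode}

\subsection{Words}
The \emph{word} of an orbit segment $(q_0,\dots,q_n)$ is the sequence of its discs, together with the sign of
$\varphi_j$ at each $0<j<n$ such that $O_{j-1}\ne O_{j+1}$. At such a collision $\varphi_j\ne0$. At the other
interior collisions $\varphi_j=O(1/L)$.

\begin{lemma}\label{lem:contract}
Let $\theta=2^{-1/6}$. Two segments with the same word satisfy
\[
|q_j-q_j'|\le C(\theta^j+\theta^{n-j}).
\]
If $s_0=s_0'$, the term $\theta^j$ can be omitted. If also $s_n=s_n'$, the segments coincide.
\end{lemma}

\begin{proof}
Write $\Delta$ for the difference between the two segments. Put
$F_j^+=\langle\Delta q_j,\Delta\vec v_j\rangle$, $F_j^-=\langle\Delta q_j,\Delta\vec v_{j-1}\rangle$ and
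$g_j=\cos\varphi_j+\cos\varphi_j'$. These are finite difference versions of the usual monotone quadratic form.
Direct computation gives
\begin{gather*}
F_j^+-F_j^-=g_j|\Delta q_j|^2,\qquad
F_{j+1}^--F_j^+=\tfrac12(\tau_j+\tau_j')|\Delta\vec v_j|^2,\\
|F_j^+|=|\Delta q_j|\,|\Delta\vec v_j|\cos\tfrac12(\varphi_j+\varphi_j').
\end{gather*}
At an interior collision, $\varphi_j$ and $\varphi_j'$ have the same sign or are both small. So
$\cos\frac12(\varphi_j+\varphi_j')\le g_j$ and $|\Delta q_j|\le|\Delta\vec v_j|+2g_j$. With
$E_j=g_j|\Delta q_j|^2+|\Delta\vec v_j|^2$, this gives $|F_j^+|\le E_j$ and $|\Delta q_j|^3\le CE_j$.

Let $f_j=F_j^+$ for $j<n$ and $f_n=F_n^-$. This sequence is nondecreasing and bounded by $4$, and
$f_{j+1}-f_{j-1}\ge E_j\ge|f_j|$. So its positive terms at least double every two steps forwards, and its
negative terms at least double every two steps backwards. Hence $-C2^{-j/2}\le f_j\le C2^{-(n-j)/2}$, which gives
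the first claim.

If $s_0=s_0'$, then $f_0\ge0$ and $|\Delta q_0|=|\Delta\vec v_0|$, which gives the second claim. If also
$s_n=s_n'$, then $f_n\le0$, so all the increments vanish.
\end{proof}

Put $\vartheta=\theta^{1/2}$. The \emph{window} of flight $j$ is the interval $[j-\ell,j+1+\ell]$, where
$\ell\ge1$ is the least integer with the following property: every segment having the same word as the orbit on
this interval has $\beta_j\ge\vartheta^\ell$. Whether the window lies in a given interval depends only on the word
there. By Lemma~\ref{lem:contract} there is $\ell_0$ such that
\begin{equation}\label{eq:window}
\beta_j\ge2\vartheta^\ell\text{ and }\ell\ge\ell_0\quad\Longrightarrow\quad
\text{the window of $j$ lies in }[j-\ell,j+1+\ell].
\end{equation}

Let $k_0$ be a large even integer, to be chosen below. Collision $k$ is the \emph{centre of a run} at $x$ if, for
$|i|\le k_0$, the disc $O_{k+i}$ is $O^x$ for even $i$ and $\hat O^x$ for odd $i$. It is a \emph{cut} if, in
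addition, the windows of the flights $j<k$ end by $k+k_0$, and those of the flights $j\ge k$ begin no earlier than
$k-k_0$. This notion is invariant under time reversal.

A word on $[-k_0,n+k_0]$ is \emph{closed} if it is the word of some segment, $0$ and $n$ are centres of runs, and
the windows of the flights $0,\dots,n-1$ lie in $[-k_0,n+k_0]$. We call $n$ its length, and we call it empty if
$n=0$. Closed words are concatenated by superposing the last run of one on the first run of the next.

\begin{lemma}\label{lem:full}
For a closed word, each pair of impact parameters $(s,s')\in(-1,1)^2$ at the two ends is attained by exactly one
segment. A concatenation of closed words is closed.
\end{lemma}

\begin{proof}
Uniqueness is Lemma~\ref{lem:contract}. The set of attained pairs is open by \eqref{eq:mirror}. It is also closed in
$(-1,1)^2$. Indeed, the margins of the flights $0,\dots,n-1$ are bounded below by the definition of windows. The other
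flights join $O^x$ to $\hat O^x$, far from all other discs, and their collisions are nearly perpendicular except at the
two ends. So every pair is attained, and the segment depends continuously on the pair.

Let $u,v$ be nonempty closed words with a common run, and fix the impact parameters at the two outer ends. Given an impact
parameter at the end of the common run, take the corresponding segment for $u$. Read off its impact parameter at the
beginning of the run, and take the corresponding segment for $v$. Read off the impact parameter of the latter at the end of
the run. This defines a continuous map from $(-1,1)$ into a compact subinterval, which has a fixed point. At the fixed point
the two segments coincide along the run, by uniqueness. So $uv$ is the word of a segment. Its windows are those of $u$ and $v$.
\end{proof}

A \emph{block} is a nonempty closed word that is not a concatenation of two nonempty closed words. Blocks are the edges of a
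graph on $\Z^2$, and the words of an orbit between consecutive cuts are blocks. Conversely, by Lemma~\ref{lem:full} and
compactness, every bi-infinite path of blocks is realized by an orbit, whose cuts are exactly the junctions.

For $k_0$ large, \eqref{eq:window} has two consequences. First, one bounce from $O^x$ to $\hat O^x$ and back is a block. We call
it the \emph{loop} $o=o_x$. Second, by Lemma~\ref{lem:connect}, any two neighbouring sites are joined by a closed word of bounded
length.

\subsection{Frequency of cuts}

\begin{lemma}\label{lem:cuts}
Let $k_0$ be large. For all $O$ and $i,n\ge0$, the states of $M_O$ with no cut in $[i,i+n]$ have measure at most $Ce^{-c\sqrt n}$.
The cuts at any given site have measure at least $c$.
\end{lemma}

Call $k$ \emph{safe} on a set $I$ of flights if it is the centre of a run and $\beta_j\ge\vartheta^{k_0/2+|j-k|}$ for all $j\in I$.
Call it \emph{very safe} if this holds with an extra factor $2$ on the right. By \eqref{eq:window}, a collision that is safe on $\Z$
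is a cut.

\begin{sublemma}\label{sub:attempt}
For $k_0$ large there are $p>0$ and $n_2$ with the following property. Let a family leave discs at time $i_0$, with $Z\le2C_1\mass$,
and let $i\ge i_0+2$. Then a fraction at least $p$ of its mass has a collision $k\in[i,i+n_2]$ that is very safe on $(i_0,\infty)$.
\end{sublemma}

\begin{proof}
By Lemma~\ref{lem:growth} there is $\delta>0$ such that, at time $i$, half of the mass lies on fronts of size at least $\delta$ and
satisfies $\beta_j\ge2\delta\vartheta^{i-j}$ for $i_0<j<i$. Divide these fronts into pieces of size between $\delta'$ and $2\delta'$. On
a piece, $\beta_j$ oscillates by at most $C\delta'3^{j-i}$. So, for $\delta'$ small, half of the mass lies on pieces on which
$\beta_j\ge\delta\vartheta^{i-j}$ throughout.

Steer each such piece to a pair $(O^x,\hat O^x)$ by Lemma~\ref{lem:connect}. Then make it bounce so as to complete a run, with centre $k$,
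covering the last disc of the run. The resulting subinterval $W'$ carries a fraction at least $c(k_0)$ of the mass of the piece. Its
flights $i\le j<k+k_0-1$ have margins bounded below independently of $k_0$. So, for $k_0$ large, $k$ is very safe on $(i_0,k+k_0-1)$.

At time $k+k_0-1$ the image of $W'$ has size at least $c$. It has bounded distortion and consists of a bounded number of homogeneous
fronts. These bounds are independent of $k_0$, because the bounces take place in the central strip. So this family has $Z\le C\mass$, with
$C$ independent of $k_0$. By \eqref{eq:margin}, the fraction of $W'$ on which $k$ fails to be very safe at a later flight is at most
$C\vartheta^{k_0/6}$. This is at most $1/4$ for $k_0$ large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cuts}]
The measure $\mu|_{M_O}$ is an integral of initial fronts with constant $\varphi_0$. Fix such a front and let $n$ be large. Put
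$h=\lfloor\sqrt n\rfloor$ and divide $[i,i+n]$ into rounds of length $4h$. In the round starting at $i'$, call a ray \emph{successful} if
some $k\in[i'+2h,i'+2h+n_2]$ is very safe on $(i'+h,i'+3h)$. At the end of each round, remove every front containing a successful ray. On
such a front these margins oscillate by at most $C3^{-h}$. So $k$ is safe on $(i'+h,i'+3h)$ for all of its rays.

The remaining family always has $Z\le C$. If its mass is at least $2^{-h/2}$ at time $i'$, then $Z\le2C_1\mass$ at time $i'+h$, by
\eqref{eq:growth}. Sublemma~\ref{sub:attempt} then shows that a fraction $p$ is removed in this round. So the mass that is never removed is
at most $Ce^{-ch}$.

A removed ray has a cut at $k$ unless $\beta_j<\vartheta^{|j-k|}$ for some $j$ with $|j-k|\ge h/2$. By \eqref{eq:margin} and time reversal,
$\mu(M_O\cap\{\beta_j<\delta\})\le C\delta^{1/3}$ for all $j\in\Z$. Summing over $j$ and $k$ gives $Cne^{-ch}$. This proves the first claim.

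For the second, consider the states that are centres of a run at $x$. They have measure at least $c$. Foliate them by fronts with constant
angle at time $-k_0$. By Lemma~\ref{lem:full}, each of these covers the last disc of the run. As in Sublemma~\ref{sub:attempt}, a fraction
$3/4$ is safe on $[0,\infty)$. By time reversal, a fraction $3/4$ is safe on $(-\infty,0)$. So at least half of these states are cuts.
\end{proof}

\subsection{Weights and durations of paths}
For a path $w$ of blocks, let $\mu\langle w\rangle$ be the measure of the cuts followed by $w$. To define its duration, consider the orbit with
blocks $\cdots oo\,w\,oo\cdots$. Let $T_x$ be the period of the periodic orbit between $O^x$ and $\hat O^x$. Put
\[
T(w)=\lim_{n\to\infty}\big(\text{duration of }o^nw\,o^n-nT_{w_-}-nT_{w_+}\big).
\]
The limit exists by Lemma~\ref{lem:contract}. We have $T(ow)=T_{w_-}+T(w)$, and $T=0$ on empty paths.

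\begin{lemma}\label{lem:four}
There is $\theta_1<1$ with the following property. Let $w$ be a path of $n\ge0$ blocks, let $u,u'$ end at $w_-$, and let $v,v'$ start at $w_+$.
Then, for $F=T$ and for $F=\log\mu\langle\cdot\rangle$,
\begin{equation}\label{eq:four}
|F(uwv)+F(u'wv')-F(uwv')-F(u'wv)|\le C\theta_1^n .
\end{equation}
Moreover $\mu\langle uv\rangle$ is comparable to $\mu\langle u\rangle\mu\langle v\rangle$, and closed words of bounded length have
$\mu\langle w\rangle\ge c$.
\end{lemma}

\begin{proof}
Split the four orbits at a cut in the middle of $w$. By Lemma~\ref{lem:contract}, the left halves of $uwv$ and $uwv'$ have lengths differing by
$O(\theta^{n/2})$. The same holds for the three other pairs of halves. This proves \eqref{eq:four} for $T$.

For a closed word $w$, let $m(w)$ be the measure of all the states whose orbit has this word. By Lemma~\ref{lem:full} and \eqref{eq:mirror},
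\[
m(w)=\iint_{(-1,1)^2}\frac{ds\,ds'}{J_w(s,s')}.
\]
Here $J_w$ is the derivative of the final impact parameter with respect to the initial direction, at constant $s$. It is the upper right entry of
the product of the matrices
$\big(\begin{smallmatrix}1&\tau_j\\0&1\end{smallmatrix}\big)$ and
$\big(\begin{smallmatrix}1&0\\2/\cos\varphi_j&1\end{smallmatrix}\big)$,
with the first and last flights each lengthened by the value of $\cos\varphi$ at their outer end. Splitting at the middle cut gives
\[
J=J^-J^+B,\qquad B=\frac1{r^-}+\frac1{\tilde r^-}+\frac2{\cos\varphi}.
\]
The factors $J^\mp$ are the analogous quantities for the two halves, and $r^-,\tilde r^-$ are the radii of the fronts arriving from the two ends.

Compare the segments for $uwv$ and $uwv'$ with the same initial impact parameter. Let flight $j$ of the left half be $d$ collisions away from the
end of $w$. Since $uw$ is closed, the window of $j$ has radius at most $d+k_0$. So $\beta_j\ge c\vartheta^d$, unless $j$ lies in the initial run,
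where the interior collisions are nearly perpendicular. By Lemma~\ref{lem:contract}, $q_j$ and $q_{j+1}$ differ by $O(\theta^d)$ between the two
segments. Hence $\log\tau_j$ and $\log\cos\varphi_j$ differ by $O(\vartheta^d)$. As $J^-$ is a polynomial with nonnegative coefficients of degree at
most one in each variable, the two values of $\log J^-$ differ by $O(\vartheta^{n/2})$. The same argument applies to $J^+$.

The factor $B$ is bounded above and below. Up to $O(3^{-n/4})$, it is determined by the flights within $n/4$ collisions of the middle cut, by
\eqref{eq:mirror}. For any two of the four segments, the same argument applied to the closed word $w$ shows that the logarithms of the parameters of
these flights differ by $O(\vartheta^{n/4})$ in total. So the four values of $\log B$ agree up to $O(\vartheta^{n/4})$.

Thus $\log J$ satisfies \eqref{eq:four} when $u,u',v,v'$ are each given one outer impact parameter. Integrating over these four parameters gives
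\eqref{eq:four} for $F=\log m$. In multiplicative form, this inequality is preserved when each of $u,u',v,v'$ is summed over a set of words.

Let $\mathcal V_N(x)$ be the set of closed words from $x$, of length at least $N$, that have no shorter closed prefix of length at least $N$. The
corresponding sets of futures are disjoint. As $N\to\infty$ their union decreases to the set of futures with infinitely many closed prefixes. By
Lemma~\ref{lem:cuts}, almost every orbit has infinitely many cuts in both directions. Therefore
\begin{equation}\label{eq:cantor}
\mu\langle w\rangle=\lim_{N\to\infty}\sum_{u\in\mathcal V_N(w_-),\ v\in\mathcal V_N(w_+)}m(\bar uwv).
\end{equation}
This gives \eqref{eq:four} for $\log\mu\langle\cdot\rangle$.

Empty words have $m$ and $\mu\langle\cdot\rangle$ bounded above and below, by Lemma~\ref{lem:cuts}. So the case $n=0$ shows that both weights are
multiplicative up to a bounded factor. By \eqref{eq:cantor}, $\mu\langle w\rangle$ is then comparable to $\psi(w_-)m(w)\psi(w_+)$, where
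$\psi(x)=\lim_N\sum_{v\in\mathcal V_N(x)}m(v)$. Taking $w$ empty shows that $\psi$ is bounded above and below. Finally, a closed word of bounded length
has bounded $J_w$, so $m(w)\ge c$.
\end{proof}

\subsection{Concluding the proof of Proposition~\ref{prop:code}}

For each site $x$, take a path $u_x$ of bounded length to a neighbouring site, with first block different from $o_x$. Put $H=H_x=u_x\bar u_x$.

Let $m$ be a large integer. We define a \emph{mark} to be a cut at the centre of a maximal string of exactly $2m$ loops. The edges are the paths of
blocks $o^m\xi\,o^m$, where $\xi$ is nonempty, neither begins nor ends with a loop, and contains no maximal string of exactly $2m$ loops. For a path $w$
of such edges, $T(w)$ is as defined above, and
\[
\mu[w]=\sum_{b,b'}\mu\langle b\,o^mw\,o^mb'\rangle,
\]
the sum being over the blocks $b,b'$ that are not loops.

\emph{Proof of (a).} Given the blocks up to a cut, the next ones are $Ho^{2m}H$ with conditional probability at least $c(m)$, by
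Lemma~\ref{lem:four}. So the probability of seeing no mark in the next $k$ blocks is at most $Ce^{-ck}$. By Lemma~\ref{lem:cuts}, the interval
$[i,i+n]$ contains at least $\sqrt n/2$ cuts, outside a set of measure $Cne^{-cn^{1/4}}$. Together these give (a).

\emph{Proof of (b).} This follows from Lemma~\ref{lem:four}. For the required edge, take for $\xi$ a path of bounded length from $x$ to $y$, with its
initial and final loops removed.

\emph{Proof of (c).} The four paths in the second inequality share the part $o^mw\,o^m$, which has at least $2m(|w|+1)$ blocks. Apply \eqref{eq:four}
and sum over the outer blocks $b,b'$. This gives the bound $C\theta_1^{2m(|w|+1)}$, which is at most $\eps^{|w|+1}$ for $m$ large. The first inequality
is obtained in the same way, with common part $o^{2m}$.

\emph{Proof of (d).} All the orbits in $[w]$, and the orbit defining $T(w)$, share the word $o^mw\,o^m$. A nonempty $w$ itself begins and ends with
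$o^m$. So Lemma~\ref{lem:contract} gives (d), with errors $O(\theta^m)$. It also gives $T(w)\ge|w|$.

\emph{Proof of (e).} Fix $x$. By \eqref{eq:four} with $u',v'$ empty,
\begin{equation}\label{eq:add}
T(u\,o^{2k}v)=T(u)+T(v)+2kT_x+O(\theta_1^{k}).
\end{equation}
Put $\Delta_l=2T(H)+2lT_x-T(Ho^{2l}H)$, so that $\Delta_l\le C\theta_1^l$. We claim that $\Delta_l\ge c_l>0$, uniformly in $x$.

Split the orbit $\cdots oH\,o^l\,|\,o^loo\cdots$ at the indicated cut. Since $H=\bar H$, the left half followed by its reversal is a broken line through
the same discs as the orbit $\cdots oHo^{2l}Ho\cdots$, with the same asymptotic behaviour at both ends. A billiard segment minimizes length among the
broken lines with the same endpoints and with vertices in the same closed discs, because length is a convex function of the vertices. So twice the
renormalized length of the left half is at least $T(Ho^{2l}H)$.

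In the right half, every flight is at least as long as the gap between $O^x$ and $\hat O^x$. The first flight is longer by an amount bounded below in terms
of $l$. Otherwise it would be so close to the periodic orbit that its past could not leave that orbit within the bounded number of collisions in $Ho^l$.
Adding the two halves gives $2T(Ho^{2l})\ge T(Ho^{2l}H)+2lT_x+c_l$, which is the claim.

Fix $l$ with $C\theta_1^l\le1/(2\omega_0)$, and then $k$ large. Put
\[
\xi_1=Ho^{2l}Ho^{4k-2l}H,\qquad\xi_2=Ho^{2k}Ho^{2k}H .
\]
By \eqref{eq:add}, $T(\xi_2v)-T(\xi_1v)=\Delta_l+O(\theta_1^k)$, uniformly in the path $v$. For $k$ large this lies in $[c_l/2,1/\omega_0]$. For $m$ large,
$e=o^m\xi_1v$ is an edge if and only if $e'=o^m\xi_2v$ is an edge. These are our pairs. By Lemma~\ref{lem:four}, $\mu[e']\ge c\mu[e]$, and
\[
\sum_v\mu[e]=\sum_b\mu\langle b\,o^{2m}\xi_1\rangle\ge c\sum_b\mu\langle b\,o^{2m}\rangle\ge c\pi_x .
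\]
These constants depend on $l$ and $k$ but not on $m$. This proves (e), with $c_*$ independent of $\eps$.\qed

\appendix
\section{Proof of Corollary~\ref{cor:quasi}}\label{app}

We only need to check (F). Changing the configuration in a bounded region does not affect (F), since a long segment has a subsegment of comparable length
outside that region. Displaced discs still contain the discs of radius $r/2$ around the original points. It is therefore enough to show that a long segment
avoiding the discs of radius $r/2$ around a cut-and-project set satisfies the conclusion of (F).

After a translation, such a set has the form
\[
\mathcal P_0=\{y:(y,y^*)\in\mathcal L,\ y^*\in\mathcal W\}.
\]
Here $\mathcal L$ is a lattice in $\R^2\times\R^k$. The window $\mathcal W$ is bounded and has nonempty interior $\mathcal W^\circ$ in the closure
$\mathcal A$ of the projection of $\mathcal L$ to $\R^k$. We include Penrose vertex sets by allowing $\mathcal A$ to be disconnected \cite{MS}. The case $k=0$
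covers periodic sets, since they contain a translate of a lattice.

The group $\mathbb T=(\R^2\times\mathcal A)/\mathcal L$ is compact, and the homomorphism $\iota(q)=(q,0)$ has dense image in it. Let $V\subset\mathbb T$ be the
image of the open set $B(0,r/2)\times(-\mathcal W^\circ)$. If $\iota(q)\in V$, then $q$ is within $r/2$ of $\mathcal P_0$.

Choose a real trigonometric polynomial $\Pi$ on $\mathbb T$, with mean $1$, which is negative outside $V$. Then
$\Pi(\iota(q))=1+\sum_jc_je^{i\langle k_j,q\rangle}$, a finite sum. All $k_j$ are nonzero, because the image of $\iota$ is dense. Average this function along a
segment of length $\ell$ and direction $\vec v$ that avoids the discs. We get
\[
1\le\sum_j\frac{2|c_j|}{\ell\,|\langle k_j,\vec v\rangle|}.
\]
So $\vec v$ is within $C/\ell$ of a direction perpendicular to one of the $k_j$.\qed

\end{document}
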